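\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\C}{{\mathcal C}}
\newcommand{\W}{{\mathcal W}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\eproof}{\hfill$\square$}

\begin{document}

\title[Spectral measures with prescribed local dimensions]{On spectral measures with prescribed support and local dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $m$ be a probability measure on $\R^d$ without atoms. We prove that there is a measure $\mu$, with the same support as $m$ and the same local dimensions at every point, such that $L^2(\mu)$ has an orthonormal basis of exponentials. Hence every perfect set is the support of a spectral measure, and the conjecture that a spectral measure cannot have components of different dimensions is false on the line. We also prove that for $\theta>1$, the set $\{\theta^n:n\ge0\}$ is a spectrum of some measure if and only if $\theta$ is not a root of a trinomial $x^a-x^b-1$.
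\end{abstract}

\maketitle

\tableofcontents

\section{\bf Introduction}

For $\lambda\in\R^d$, write $e_\lambda(x)=e^{2\pi i\langle\lambda,x\rangle}$. A Borel probability measure $\mu$ on $\R^d$ is {\it spectral} if there is a countable set $\Lambda$, called a {\it spectrum}, for which $e_\Lambda=\{e_\lambda:\lambda\in\Lambda\}$ is an orthonormal basis of $L^2(\mu)$. The subject began with Fuglede's work on Lebesgue measure on a domain \cite{F}, and the first singular continuous example was the quarter Cantor measure of Jorgensen and Pedersen \cite{JP}. The singular examples on the line that we know of are all built from Hadamard matrices placed at successive scales. They include self-similar measures \cite{LW,AL2}, Moran measures of arbitrary Hausdorff dimension \cite{DS}, and recently Salem measures \cite{LSX}.

Among self-similar measures, spectrality is a rigid property. Extending \cite{D}, Dai, He and Lau \cite{DHL} proved that the measure $\mu_{\rho,N}$ with contraction ratio $\rho$ and $N$ consecutive digits is spectral only when $1/\rho$ is an integer divisible by $N$. Lu \cite{Lu} has shown that $1/\rho$ must be an integer for every integer digit set, and the probability weights must be equal \cite{DL,DC}.

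One may ask how much of this rigidity is due to spectrality alone. He, Lai and Lau \cite{HLL} proved that a measure with an exponential frame is discrete, absolutely continuous or singular continuous, and never a mixture. The following refinement was then conjectured (see \cite{HLL,DL} and the account in \cite{Lev}):

\medskip
{\it A measure with an exponential frame, and in particular a spectral measure, cannot have components of different dimensions.}
\medskip

\noindent Lev \cite{Lev} disproved this for frames in higher dimensions, by placing two measures on complementary subspaces. Orthonormal bases for such sums were studied in \cite{LLP,MW}, where the spectral examples have components of equal dimension. In the plane one can also lift Lebesgue measure on $[0,1]$ to a graph of variable roughness, and this measure has the spectrum $\Z\times\{0\}$ (compare \cite{LL}). Neither device is available on the line. There the evidence has favored the conjecture: for instance, the sum of the Cantor measures with ratios $1/4$ and $1/16$ has no exponential frame \cite{FL}. To our knowledge the conjecture has remained open on the line.

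A related question is which sets can be the support of a spectral measure. The natural measures on the middle-third Cantor set and on the sphere do not even have exponential frames \cite{PLT,ILLW}.

\bigskip

In this paper we answer both questions, by showing that the distribution of mass of a continuous measure can be imitated by a spectral measure almost without loss. A {\it box} is a product of $d$ intervals of any type, possibly unbounded or degenerate. A {\it gauge} is a non-increasing function $\omega:(0,1]\to(1,\infty)$ with $\omega(t)\to\infty$ as $t\to0$. A measure is {\it Rajchman} if its Fourier transform vanishes at infinity. Our main result is

\begin{theo}\label{th1.1}
Let $m$ be a probability measure on $\R^d$ without atoms, and let $\omega$ be a gauge. Then there is a singular spectral measure $\mu$ which vanishes on the same boxes as $m$, and which satisfies
\begin{equation}\label{eq1.1}
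\frac1{\omega(m(I))}\ \le\ \frac{\mu(I)}{m(I)}\ \le\ \omega(m(I))
\end{equation}
for every box $I$ with $m(I)>0$. One can require in addition that

{\rm(i)} $\mu$ has a spectrum which is linearly independent over $\Q$;

{\rm(ii)} $\mu(E)=1$, where $E$ is a given Borel set with $m(E)=1$;

{\rm(iii)} $\mu$ is Rajchman if $m$ is.
\end{theo}

The gauge may grow as slowly as we please, but it cannot be replaced by a constant (see \S6). Recall that the lower and upper local dimensions of $\mu$ at a point $x$ of its support are the lower and upper limits of $\log\mu(x+[-r,r]^d)/\log r$ as $r\to0$.

\begin{coro}\label{co1.2}
For every probability measure $m$ without atoms, there is a spectral measure with the same support and the same lower and upper local dimensions at every point. In particular, for $0<\alpha<\beta\le1$ there is a spectral measure on $\R$ whose support is the union of two disjoint compact sets of positive measure, with local dimension $\alpha$ at every point of the first and $\beta$ at every point of the second.
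\end{coro}

\begin{coro}\label{co1.3}
A nonempty closed set $K\subset\R^d$ is the support of a spectral measure if and only if $K$ has no isolated point, or $K$ is finite and its uniform measure is spectral.
\end{coro}

The proof may be compared with the argument for rational contractions in \cite[\S5]{DHL}. There an orthogonal set is examined level by level, through the defect $1-Q_n(\xi)$ in Parseval's identity for $e_\xi$. However the frequencies are selected, the $n$-th level removes at most a proportion $O(n^{-2\beta})$ of the defect, with $\beta>1$. These proportions are summable, so the set is incomplete. Our estimate for the defect goes in the opposite direction, and we select the measure together with the frequencies. A step has three parts:

\vspace{0.1cm}
(i) take a large frequency $\tau$ and multiply the measure by $1+2\operatorname{Re}(g\,\overline{e_\tau})$, where $g$ is a small multiple of the part of $e_\xi$ not yet captured;

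\vspace{0.1cm}
(ii) restore exact orthogonality by a small linear correction (Propositions \ref{pr4.1} and \ref{pr5.1});

\vspace{0.1cm}
(iii) check that the $n$-th step lowers the defect $\delta$ by at least $c\delta^2/n$ (Lemma \ref{le3.3} and Theorem \ref{th3.4}).

\vspace{0.1cm}
\noindent This time the series diverges, and the limit is a basis. No Hadamard matrix is used.

The factors in (i) are a variant of those in a Riesz product \cite[Chapter V]{Z}. The correction in (ii) is in the spirit of Krengel's theorem on weakly wandering vectors \cite{K}, which yields infinite orthogonal sets but not completeness. Controlling a residual through the $\ell^1$ norm of its coefficients, as in (iii), is familiar from greedy approximation \cite{DT}.

\medskip

The method also applies when the frequencies are given and the measure is sought. Certain self-affine measures were known to have arbitrarily sparse spectra \cite{DHLai,AL1}, but those spectra are fitted to the arithmetic of the measure.

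\begin{theo}\label{th1.4}
{\rm(i)} Every increasing sequence of positive numbers $\lambda_n$ with $\liminf\lambda_{n+1}/\lambda_n>2$ is a spectrum of some probability measure on $\R$.

{\rm(ii)} Let $\theta>1$. Then $\{\theta^n:n\ge0\}$ is a spectrum of some probability measure on $\R$ if and only if there are no integers $a>b\ge0$ with $\theta^a=\theta^b+1$.

In both cases the measure can be taken singular and Rajchman, with a compact interval as its support.
\end{theo}

Thus the powers of $3$, of $3/2$ and of $\pi$ are spectra, while the powers of $2$ and of the golden ratio are not. In particular the constant $2$ in (i) is sharp.

\medskip

Section 2 contains the criterion for a spectrum and the choice of large frequencies. In Section 3 we carry out the iteration, assuming that the correction can be made. The correction for finite sets is given in Section 4, where Theorem \ref{th1.1} and its corollaries are proved. Section 5 treats lacunary sets, and Section 6 discusses sharpness and two questions.

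\bigskip

\section{\bf Preliminaries}

For a finite complex measure $\sigma$, let $\widehat\sigma(\xi)=\int\overline{e_\xi}\,d\sigma$. Following \cite{DHL}, we say that $\Lambda$ is a {\it bi-zero set} of a probability measure $\mu$ if $\widehat\mu(\lambda-\lambda')=0$ for all distinct $\lambda,\lambda'\in\Lambda$. This means that $e_\Lambda$ is orthonormal in $L^2(\mu)$. Put
$$
Q_{\mu,\Lambda}(\xi)=\sum_{\lambda\in\Lambda}|\widehat\mu(\lambda-\xi)|^2 .
$$
We need the criterion of \cite{JP} in the following form, which does not require compact support.

\begin{lem}\label{le2.1}
If $\Lambda$ is a bi-zero set of $\mu$, then $Q_{\mu,\Lambda}\le1$. If moreover $Q_{\mu,\Lambda}=1$ on a dense subset of $\R^d$, then $\Lambda$ is a spectrum of $\mu$.
\end{lem}

\noindent{\bf Proof.} The number $Q_{\mu,\Lambda}(\xi)$ is the squared norm of the projection of $e_\xi$ onto the closed span $H$ of $e_\Lambda$. So it is at most $1$, with equality exactly when $e_\xi\in H$. The map $\xi\mapsto e_\xi$ is continuous into $L^2(\mu)$, hence under the second hypothesis $H$ contains all exponentials. These are complete by the uniqueness theorem for Fourier transforms. \eproof

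\medskip

The next two facts are known (see \cite{HLL}), and we include the short proofs.

\begin{lem}\label{le2.2}
Let $\Lambda$ be a spectrum of $\mu$.

{\rm(i)} If $\mu$ has an atom, then $\mu$ is the uniform measure on a finite set.

{\rm(ii)} If $\sup_y\#\big(\Lambda\cap(y+[-R,R]^d)\big)=o(R^d)$ as $R\to\infty$, then $\mu$ is singular.
\end{lem}

\noindent{\bf Proof.} (i) Parseval's identity for the indicator of an atom $x$ gives $\mu(\{x\})=1/\#\Lambda$. Hence $\Lambda$ is finite, $L^2(\mu)$ is finite dimensional, and all atoms have the same mass.

(ii) Otherwise there is a Borel set $F$ with $\mu(F)>0$ such that $\sigma=\mu|_F$ has a bounded Lebesgue density. Then $\widehat\sigma\in L^2(\R^d)$, and Parseval's identity gives $\sum_{\lambda}|\widehat\sigma(\lambda+\zeta)|^2=\mu(F)$ for all $\zeta$. Integrating over $\zeta\in[-R,R]^d$, we obtain $(2R)^d\mu(F)=o(R^d)$, a contradiction. \eproof

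\medskip

Note that (ii) applies to every sequence with $\liminf|\lambda_{n+1}|/|\lambda_n|>1$, because the supremum is then $O(\log R)$.

\medskip

From now on, $m$ is a probability measure without atoms. We call a sequence $\{\tau_k\}$ in $\R^d$ {\it mixing} for $m$ if
\begin{equation}\label{eq2.1}
\int f\,e_{\tau_k}\,dm\to0\quad\text{and}\quad\int f\,e_{2\tau_k}\,dm\to0\qquad\text{for all } f\in L^1(m).
\end{equation}
By conjugation, the same then holds with $-\tau_k$ in place of $\tau_k$. Also $|\tau_k|\to\infty$, since a finite limit point $\tau$ would give $\int fe_\tau\,dm=0$ for all $f$.

\begin{lem}\label{le2.3}
There is a mixing sequence for $m$ which is linearly independent over $\Q$. If $m$ is Rajchman, then so is $fm$ for each $f\in L^1(m)$, and every sequence tending to infinity is mixing.
\end{lem}

\noindent{\bf Proof.} Let $f_1,f_2,\ldots$ be dense in $L^1(m)$, and set
$$
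\Phi_k(\tau)=\sum_{i\le k}\Big(\Big|\int f_ie_\tau\,dm\Big|^2+\Big|\int f_ie_{2\tau}\,dm\Big|^2\Big).
$$
The measures $f_im$ have no atoms, so by Wiener's theorem the mean of $\Phi_k$ over $[-R,R]^d$ tends to $0$ as $R\to\infty$. Hence $\{\Phi_k<1/k\}$ has positive Lebesgue measure. Choose $\tau_k$ in this set and outside the rational span of $\tau_1,\ldots,\tau_{k-1}$. Then \eqref{eq2.1} holds for each $f_i$, and so for all $f$.

The second assertion is clear when $f$ is a trigonometric polynomial, and these are dense in $L^1(m)$. \eproof

\begin{lem}\label{le2.4}
Let $\C$ consist of all boxes, together with a sequence of Borel sets $G_l$ such that $m(G_l)\to0$. If $\{\tau_k\}$ is mixing and $f$ is a bounded Borel function, then
$$
\sup_{C\in\C}\Big|\int_Cf\,e_{\pm\tau_k}\,dm\Big|\to0 .
$$
\end{lem}

\noindent{\bf Proof.} By \eqref{eq2.1} the integral tends to $0$ for each fixed $C$. So it suffices to show that $\C$ is totally bounded for the distance $m(C\triangle C')$. Fix a coordinate $i$ and a sign. The sets $\{\pm x_i<t\}$ and $\{\pm x_i\le t\}$, with $-\infty\le t\le\infty$, are totally ordered by inclusion. For two of them $m(C\triangle C')=|m(C)-m(C')|$, hence they form a totally bounded family. A box is an intersection of $2d$ such sets, so the boxes are totally bounded too. Finally, $G_l$ converges to the empty set. \eproof

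\bigskip

\section{\bf Completion of bi-zero sets}

In this section we fix $m$ and a mixing sequence $\{\tau_k\}$.

\begin{defi}\label{de3.1}
We call $(\nu,\Lambda)$ an {\it admissible pair} if $\nu=wm$ is a probability measure with $0<\inf w\le\sup w<\infty$, if $\Lambda$ is a nonempty countable bi-zero set of $\nu$, and if $\sum_{\lambda\in\Lambda}|\widehat\nu(\lambda-\xi)|<\infty$ for every $\xi\in\R^d$.
\end{defi}

Given an admissible pair, a point $\xi$ and a number $0<\eta\le1/8$, put $c_\lambda=\widehat\nu(\lambda-\xi)$ and
\begin{equation}\label{eq3.1}
\delta=1-\sum_{\lambda\in\Lambda}|c_\lambda|^2,\qquad S=1+\sum_{\lambda\in\Lambda}|c_\lambda|,\qquad g=\frac\eta S\Big(e_\xi-\sum_{\lambda\in\Lambda}c_\lambda e_\lambda\Big).
\end{equation}
We call $\delta=1-Q_{\nu,\Lambda}(\xi)$ the {\it defect} at $\xi$. The expression in parentheses is the component of $e_\xi$ orthogonal to $e_\Lambda$ in $L^2(\nu)$, and it is bounded by $S$. Therefore
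\begin{equation}\label{eq3.2}
|g|\le\eta,\qquad\widehat{g\nu}(\lambda)=0\ \ (\lambda\in\Lambda),\qquad\int e_\xi\,\overline g\,d\nu=\frac{\eta\delta}S .
\end{equation}

\begin{defi}\label{de3.2}
A class $\A$ of admissible pairs is {\it flexible} if the following holds. For each $(\nu,\Lambda)\in\A$, each $\xi\in\R^d$ and each $0<\eta\le1/8$, there are real Borel functions $h_k$, defined for large $k$, such that
\begin{equation}\label{eq3.3}
\nu^{(k)}=\big(1+g\,\overline{e_{\tau_k}}+\overline g\,e_{\tau_k}+h_k\big)\nu,\qquad\Lambda^{(k)}=\Lambda\cup\{\tau_k\}
\end{equation}
satisfy

\vspace{0.1cm}
(F1) $\sup|h_k|\to0$;

\vspace{0.1cm}
(F2) $(\nu^{(k)},\Lambda^{(k)})\in\A$;

\vspace{0.1cm}
(F3) $\sum_{\lambda\in\Lambda\setminus\{\tau_k\}}\big|\widehat{\nu^{(k)}}(\lambda-\xi)-\widehat\nu(\lambda-\xi)\big|\to0$.
\end{defi}

We allow $\tau_k\in\Lambda$, and this will be the case in Section 5. Taking Fourier transforms in \eqref{eq3.3} gives
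\begin{equation}\label{eq3.4}
\widehat{\nu^{(k)}}(\zeta)=\widehat\nu(\zeta)+\widehat{g\nu}(\zeta+\tau_k)+\widehat{\overline g\nu}(\zeta-\tau_k)+\widehat{h_k\nu}(\zeta).
\end{equation}

\begin{lem}\label{le3.3}
In the situation of Definition \ref{de3.2}, let $\delta^{(k)}$ and $S^{(k)}$ be the numbers \eqref{eq3.1} for the pair $(\nu^{(k)},\Lambda^{(k)})$ at the same point $\xi$. Let $\C$ be as in Lemma \ref{le2.4}. Then, as $k\to\infty$:

{\rm(i)} $\frac12\nu\le\nu^{(k)}\le2\nu$ eventually;

{\rm(ii)} $\widehat{\nu^{(k)}}\to\widehat\nu$ pointwise, and $\sup_{C\in\C}|\nu^{(k)}(C)-\nu(C)|\to0$;

{\rm(iii)} $\delta^{(k)}\to\delta-(\eta\delta/S)^2$ and $S^{(k)}\to S+\eta\delta/S$;

{\rm(iv)} if $m$ is Rajchman, then $|\widehat{\nu^{(k)}}-\widehat\nu|\le2\eta\,{\bf 1}_{U_k}+o(1)$ uniformly on $\R^d$, where $U_k=\{\zeta:\frac12|\tau_k|\le|\zeta|\le\frac32|\tau_k|\}$.
\end{lem}

\noindent{\bf Proof.} Part (i) follows from $|g|\le1/8$ and (F1). Part (ii) follows from (F1), \eqref{eq2.1} and Lemma \ref{le2.4}.

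For (iii), take $\zeta=\tau_k-\xi$ in \eqref{eq3.4}. The terms $\widehat\nu(\tau_k-\xi)$ and $\widehat{g\nu}(2\tau_k-\xi)$ tend to $0$ by \eqref{eq2.1}, and the last term tends to $0$ by (F1). The remaining term does not depend on $k$, and by \eqref{eq3.2},
$$
\widehat{\nu^{(k)}}(\tau_k-\xi)\ \to\ \widehat{\overline g\nu}(-\xi)=\frac{\eta\delta}S .
$$
By (F3), the coefficients with index $\lambda\ne\tau_k$ change by $o(1)$ in $\ell^1$, and hence in $\ell^2$. If $\tau_k\in\Lambda$, the old coefficient $\widehat\nu(\tau_k-\xi)$ that has been replaced is $o(1)$. This proves (iii).

For (iv), the transforms $\widehat{g\nu}$ and $\widehat{\overline g\nu}$ are bounded by $\eta$, and they vanish at infinity by Lemma \ref{le2.3}. Since $|\zeta\pm\tau_k|>|\tau_k|/2$ outside $U_k$, the claim follows from \eqref{eq3.4}. \eproof

\begin{theo}\label{th3.4}
Let $\A$ be flexible and $(\nu_0,\Lambda_0)\in\A$. Let $\omega$ be a gauge, and let $E$ be a Borel set with $m(E)=1$. Then there are a probability measure $\mu$ and a finite or infinite subsequence $\{\tau_{k_n}\}$, with $|\tau_{k_{n+1}}|>3|\tau_{k_n}|$, such that

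{\rm(i)} $\Lambda=\Lambda_0\cup\{\tau_{k_n}\}_n$ is a spectrum of $\mu$;

{\rm(ii)} $\mu$ vanishes on the same boxes as $\nu_0$, and \eqref{eq1.1} holds with $\nu_0$ in place of $m$;

{\rm(iii)} $\mu(E)=1$, and $\mu$ is Rajchman if $m$ is.
\end{theo}

\noindent{\bf Proof.} We first fix the parameters. Choose open sets $G_l\supset\R^d\setminus E$ with $m(G_l)\to0$, and let $\C$ consist of these and all boxes. Choose $1=t_0>t_1>\cdots$ tending to $0$, with $\omega(t_n)\ge2^{n+1}$ for $n\ge1$. Put $\kappa=\min\{1/2,\,1-1/\omega(1)\}$ and $\varepsilon_n=\kappa\,2^{-2n-1}t_{n+1}$, so that
\begin{equation}\label{eq3.5}
r_n:=\sum_{i\ge n}\varepsilon_i\le\kappa\,2^{-n}t_{n+1}.
\end{equation}
Let $\xi_1,\xi_2,\ldots$ be a sequence in which each point of $\Q^d$ occurs infinitely often, and let $\eta_j=1/(8j)$.

\medskip
{\it The construction.} We build pairs $(\nu_n,\Lambda_n)\in\A$ in rounds $j=1,2,\ldots$. At the end of round $i$ we shall record a finite subset $P_i$ of the current bi-zero set such that
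\begin{equation}\label{eq3.6}
Q_{\nu,P_i}(\xi_i)>1-1/i
\end{equation}
for the current measure $\nu$, and all later measures will also satisfy \eqref{eq3.6}.

Suppose that we are in round $j$, with current pair $(\nu_n,\Lambda_n)$. Let $\delta_n$ and $S_n$ be its numbers \eqref{eq3.1} at $\xi_j$. If $\delta_n<1/j$, we choose a finite $P_j\subset\Lambda_n$ satisfying \eqref{eq3.6}, and the round ends. If $\delta_n\ge1/j$, we apply Definition \ref{de3.2} with $\xi=\xi_j$ and $\eta=\eta_j$, and set $(\nu_{n+1},\Lambda_{n+1})=(\nu_n^{(k)},\Lambda_n^{(k)})$. Here $k=k_n$ is so large that

\vspace{0.1cm}
(a) $\frac12\nu_n\le\nu_{n+1}\le2\nu_n$, and for $n\ge1$, $k_n>k_{n-1}$ and $|\tau_{k_n}|>3|\tau_{k_{n-1}}|$;

\vspace{0.1cm}
(b) $|\nu_{n+1}(C)-\nu_n(C)|\le\varepsilon_n$ for all $C\in\C$;

\vspace{0.1cm}
(c) at the point $\xi_j$, we have $S_{n+1}^2\le S_n^2+1$ and $\delta_{n+1}\le\delta_n-\eta_j^2\delta_n^2/(2S_n^2)$;

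\vspace{0.1cm}
(d) $\nu_{n+1}$ satisfies \eqref{eq3.6} for all $i<j$;

\vspace{0.1cm}
(e) if $m$ is Rajchman, then $|\widehat{\nu_{n+1}}-\widehat{\nu_n}|\le2\eta_j{\bf 1}_{U_{k_n}}+\varepsilon_n$.

\vspace{0.1cm}
\noindent All of this is possible by Lemma \ref{le3.3}. For (c), we use $\delta_n>0$ and
$$
(S+\eta\delta/S)^2\le S^2+2\eta+\eta^2<S^2+1 .
$$
For (d), we use that \eqref{eq3.6} is a strict inequality in finitely many values of the Fourier transform.

We claim that every round ends. If round $j$ began at the index $n$ and never ended, then (c) would give $S_{n+l}^2\le S_n^2+l$ for all $l$, and
$$
1\ \ge\ \sum_{l\ge0}(\delta_{n+l}-\delta_{n+l+1})\ \ge\ \frac{\eta_j^2}{2j^2}\sum_{l\ge0}\frac1{S_n^2+l}\ =\ \infty .
$$
This proves the claim. If only finitely many steps are made in all the rounds together, we extend the sequence $(\nu_n,\Lambda_n)$ by repeating its last term.

\medskip
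{\it The limit measure.} By (b), the distribution functions of the $\nu_n$ converge uniformly. Their limit is the distribution function of a probability measure $\mu$, and $\nu_n\to\mu$ weakly. Moreover
\begin{equation}\label{eq3.7}
|\mu(I)-\nu_n(I)|\le r_n\qquad\text{for every box }I.
\end{equation}
Indeed, if $I$ is a product of intervals $(a,b]$, then $\nu_n(I)\to\mu(I)$ by inclusion and exclusion, and \eqref{eq3.7} follows from (b). The indicator of any other box is a pointwise limit of indicators of such boxes, so dominated convergence gives the general case.

\medskip
{\it Proof of {\rm(i)}.} We have $\Lambda=\bigcup_n\Lambda_n$, and $\widehat{\nu_n}\to\widehat\mu$ pointwise. Hence $\Lambda$ is a bi-zero set of $\mu$. Passing to the limit in \eqref{eq3.6}, we get
$$
Q_{\mu,\Lambda}(\xi_i)\ge Q_{\mu,P_i}(\xi_i)\ge1-1/i .
$$
Each rational point occurs infinitely often among the $\xi_i$, so $Q_{\mu,\Lambda}=1$ on $\Q^d$. By Lemma \ref{le2.1}, $\Lambda$ is a spectrum.

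\medskip
{\it Proof of {\rm(ii)}.} If $\nu_0(I)=0$, then $\nu_n(I)=0$ for all $n$, and $\mu(I)=0$ by \eqref{eq3.7}. Otherwise, choose $n$ with $t_{n+1}<\nu_0(I)\le t_n$. By (a), $2^{-n}\nu_0(I)\le\nu_n(I)\le2^n\nu_0(I)$. Then \eqref{eq3.5} and \eqref{eq3.7} give $|\mu(I)-\nu_n(I)|\le\kappa\,\nu_n(I)$, and therefore
$$
(1-\kappa)2^{-n}\le\frac{\mu(I)}{\nu_0(I)}\le(1+\kappa)2^n .
$$
For $n\ge1$, this implies \eqref{eq1.1} because $\omega(\nu_0(I))\ge2^{n+1}$. For $n=0$, it does so because $1-\kappa\ge1/\omega(1)$ and $1+\kappa\le\omega(1)$.

\medskip
{\it Proof of {\rm(iii)}.} Since $G_l$ is open, weak convergence and (b) give
$$
\mu(\R^d\setminus E)\le\mu(G_l)\le\liminf_{i\to\infty}\nu_i(G_l)\le\nu_n(G_l)+r_n .
$$
Letting $l\to\infty$ and then $n\to\infty$, we obtain $\mu(E)=1$.

Now let $m$ be Rajchman. The sets $U_{k_n}$ are disjoint by (a). If $\nu_n$ is the current measure at the start of round $j$, then (e) yields $\sup|\widehat\mu-\widehat{\nu_n}|\le2\eta_j+\sum_{i\ge n}\varepsilon_i$. If there are infinitely many steps, this bound tends to $0$ with $j$. If there are finitely many, $\mu$ is one of the $\nu_n$. Each $\nu_n$ is Rajchman by Lemma \ref{le2.3}, so in both cases $\mu$ is Rajchman. \eproof

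\bigskip

\section{\bf Spectrality with prescribed distribution of mass}

It remains to produce a flexible class that contains a pair with measure $m$. In higher dimensions, distinct exponentials can be linearly dependent in $L^2(m)$, so we carry their independence along as part of the induction.

\begin{prop}\label{pr4.1}
Let $\{\tau_k\}$ be mixing for $m$. Let $\A$ be the class of admissible pairs $(\nu,\Lambda)$ such that $\Lambda$ is finite and the functions $e_\gamma$, $\gamma\in\Lambda-\Lambda$, are linearly independent in $L^2(m)$. Then $\A$ is flexible.
\end{prop}

\noindent{\bf Proof.} Fix $(\nu,\Lambda)\in\A$, $\xi$ and $\eta$. Let $g$ be given by \eqref{eq3.1}, and write $\tau=\tau_k$. For large $k$, the set $\Delta=\Lambda^{(k)}-\Lambda^{(k)}$ is the disjoint union
$$
\Delta=(\Lambda-\Lambda)\ \cup\ (\Lambda-\tau)\ \cup\ (\tau-\Lambda).
$$
Consider the Gram matrix $G_k=[\widehat\nu(\gamma-\gamma')]_{\gamma,\gamma'\in\Delta}$, written in blocks according to this union. Its size does not depend on $k$.

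The first diagonal block is a fixed matrix, which is invertible by the definition of $\A$. The other two diagonal blocks are identity matrices, because $\Lambda$ is a bi-zero set of $\nu$. Each entry outside these blocks has the form $\widehat\nu(\zeta\pm\tau)$ or $\widehat\nu(\zeta\pm2\tau)$ with $\zeta$ independent of $k$, and so tends to $0$ by \eqref{eq2.1}. Hence $G_k$ converges to an invertible matrix, and $G_k^{-1}$ exists and is bounded for large $k$.

Let $\sigma=(1+g\,\overline{e_\tau}+\overline g\,e_\tau)\nu$. For $\gamma\in\Delta$, define
$$
b_\gamma=\widehat\sigma(\gamma)-{\bf 1}_{\{0\}}(\gamma)=\widehat\nu(\gamma)-{\bf 1}_{\{0\}}(\gamma)+\widehat{g\nu}(\gamma+\tau)+\widehat{\overline g\nu}(\gamma-\tau).
$$
We claim that every $b_\gamma$ tends to $0$. For $\gamma\in\Lambda-\Lambda$, the first two terms cancel and the other two tend to $0$. For $\gamma=\lambda-\tau$,
$$
b_\gamma=\widehat\nu(\lambda-\tau)+\widehat{g\nu}(\lambda)+\widehat{\overline g\nu}(\lambda-2\tau).
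$$
The middle term is zero by \eqref{eq3.2}, and the other two tend to $0$. Since $\sigma$ is real, $b_{-\gamma}=\overline{b_\gamma}$, which takes care of $\gamma=\tau-\lambda$. This proves the claim.

Now put $a=-G_k^{-1}b$ and $h_k=\sum_{\gamma\in\Delta}a_\gamma e_\gamma$. Then $\sup|h_k|\le\sum|a_\gamma|\to0$, which is (F1), and
$$
\widehat{h_k\nu}(\gamma)=-b_\gamma\qquad(\gamma\in\Delta).
$$
The vector $(\overline{a_{-\gamma}})_\gamma$ solves the same linear system as $a$. So it equals $a$, and $h_k$ is real.

For large $k$, the measure $\nu^{(k)}=\sigma+h_k\nu$ lies between $\nu/2$ and $2\nu$. Its Fourier transform is $1$ at $0$ and vanishes on $\Delta\setminus\{0\}$. Thus it is a probability measure with $\Lambda^{(k)}$ as a bi-zero set. As $G_k$ is invertible, the $e_\gamma$, $\gamma\in\Delta$, are independent in $L^2(\nu)$, and hence in $L^2(m)$. This proves (F2). Finally, $\Lambda$ is finite, so (F3) follows from \eqref{eq3.4}, \eqref{eq2.1} and (F1). \eproof

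\bigskip

\noindent{\bf Proof of Theorem \ref{th1.1}.} Take a mixing sequence which is linearly independent over $\Q$ (Lemma \ref{le2.3}). The pair $(m,\{\tau_1\})$ belongs to the class in Proposition \ref{pr4.1}. Theorem \ref{th3.4} gives a spectral measure $\mu$ which vanishes on the same boxes as $m$ and satisfies \eqref{eq1.1}, (ii) and (iii). Its spectrum is a subset of $\{\tau_k\}$, which gives (i). Since $|\tau_{k_{n+1}}|>3|\tau_{k_n}|$, the measure is singular by Lemma \ref{le2.2}(ii). \eproof

\bigskip

\noindent{\bf Proof of Corollary \ref{co1.2}.} Apply Theorem \ref{th1.1} with $\omega(t)=2+\log(1/t)$. The measures $\mu$ and $m$ vanish on the same boxes, so they have the same support. Let $x$ be in this support and $I_r=x+[-r,r]^d$. Then $m(I_r)>0$, and $m(I_r)\to0$ as $r\to0$ because $m$ has no atoms. By \eqref{eq1.1},
$$
\log\mu(I_r)=(1+o(1))\log m(I_r),
$$
and the local dimensions agree.

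For the second assertion, let $m_1$ and $m_2$ be the Bernoulli convolutions with contraction ratios $2^{-1/\alpha}$ and $2^{-1/\beta}$, translated into disjoint compact intervals. They have local dimension $\alpha$ and $\beta$, respectively, at every point of their supports. Take $m=(m_1+m_2)/2$. By \eqref{eq1.1}, $\mu$ gives positive mass to both intervals. \eproof

\bigskip

\noindent{\bf Proof of Corollary \ref{co1.3}.} An isolated point of the support is an atom, so the necessity follows from Lemma \ref{le2.2}(i). For the sufficiency, only the case where $K$ has no isolated point needs proof. Let $B_1,B_2,\ldots$ be the open balls with rational center and radius that meet $K$. Each $K\cap B_l$ contains a Cantor set, and so carries a probability measure $m_l$ without atoms. The measure $m=\sum_l2^{-l}m_l$ has no atoms and has support $K$. Now apply Corollary \ref{co1.2}. \eproof

\bigskip

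\section{\bf Spectrality of lacunary sets}

Here $d=1$, and the set $\Lambda$ is given in advance. We must therefore maintain infinitely many orthogonality relations at each step. A set is {\it $s$-separated} if its distinct points are at distance at least $s$, and {\it separated} if this holds for some $s>0$.

\begin{prop}\label{pr5.1}
Let $\Lambda\subset\R$, and suppose that $\Delta=\Lambda-\Lambda$ is $s$-separated. Suppose also that $\Lambda$ contains a sequence $\tau_k\to\infty$ such that
\begin{equation}\label{eq5.1}
\dist\big(\tau_k,\ \Delta\setminus(\tau_k-\Lambda)\big)\to\infty
\end{equation}
and
\begin{equation}\label{eq5.2}
\dist\big(\pm\tau_k,\ \Lambda\setminus\{\tau_k\}\big)\to\infty .
\end{equation}
Then $\Lambda$ is a spectrum of a Rajchman measure with support $[-2/s,2/s]$.
\end{prop}

\noindent{\bf Proof.} Put $L=2/s$, and let $m$ have the density $L^{-1}(1-|x|/L)$ on $[-L,L]$. Then
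$$
\widehat m(\zeta)=\Big(\frac{\sin\pi L\zeta}{\pi L\zeta}\Big)^2,
$$
so $m$ is Rajchman and $\{\tau_k\}$ is mixing. Note that $\Lambda$ is also $s$-separated, since a translate of it lies in $\Delta$.

Let $\W$ be the algebra of functions $f=\sum_la_le_{\zeta_l}$ with distinct real $\zeta_l$ and $\|f\|_\W=\sum|a_l|<\infty$. It is closed under conjugation. There is a constant $C$ such that, for $f\in\W$,
\begin{equation}\label{eq5.3}
\sup_X\sum_{x\in X}|\widehat{fm}(x)|\le C\|f\|_\W,\qquad\lim_{R\to\infty}\ \sup_X\sum_{x\in X,\ |x|\ge R}|\widehat{fm}(x)|=0,
\end{equation}
where $X$ ranges over the $s$-separated sets. For $f=e_\zeta$, both statements follow from the quadratic decay of $\widehat m$, with $C$ independent of $\zeta$. The first extends to $\W$ by summation, and the second then extends by approximation with finite sums.

Let $G$ be the operator on $\ell^1(\Delta)$ with matrix $[\widehat m(\gamma-\gamma')]$. Its diagonal entries equal $1$, and the other entries of each column have absolute sum at most
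$$
2\sum_{l\ge1}(\pi Lsl)^{-2}=\frac1{12}.
$$
Hence $G$ is invertible and $\|G^{-1}-I\|\le1/11$. For $b\in\ell^1(\Delta)$, put $p_b=\sum_\gamma(G^{-1}b)_\gamma\,e_\gamma$. Then
\begin{equation}\label{eq5.4}
\widehat{p_bm}(\gamma)=b_\gamma\ \ (\gamma\in\Delta),\qquad\|p_b\|_\W\le2\|b\|_1 .
\end{equation}
As in Proposition \ref{pr4.1}, $p_b$ is real if $b_{-\gamma}=\overline{b_\gamma}$ for all $\gamma$.

Let $\A$ be the class of admissible pairs $(wm,\Lambda)$ with $w\in\W$ and with our fixed set $\Lambda$. The summability required in Definition \ref{de3.1} is automatic by \eqref{eq5.3}. For $b={\bf 1}_{\{0\}}$, the function $w_0=p_b$ is real and $|w_0-1|\le1/11$. By \eqref{eq5.4}, $(w_0m,\Lambda)\in\A$.

We show that $\A$ is flexible. Fix $(\nu,\Lambda)\in\A$ with $\nu=wm$, fix $\xi$ and $\eta$, and write $\tau=\tau_k$. The function $g$ in \eqref{eq3.1} belongs to $\W$. Let $\sigma=(1+g\,\overline{e_\tau}+\overline g\,e_\tau)\nu$. For $\gamma\in\Delta$ we have $\widehat\nu(\gamma)={\bf 1}_{\{0\}}(\gamma)$, and so
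$$
b_\gamma:=\widehat\sigma(\gamma)-{\bf 1}_{\{0\}}(\gamma)=\widehat{g\nu}(\tau+\gamma)+\overline{\widehat{g\nu}(\tau-\gamma)} .
$$
Since $\Delta$ is symmetric,
$$
\|b\|_1\le2\sum_{\gamma\in\Delta}|\widehat{g\nu}(\tau-\gamma)| .
$$
The terms with $\gamma\in\tau-\Lambda$ vanish by \eqref{eq3.2}. In the other terms, $|\tau-\gamma|\to\infty$ uniformly by \eqref{eq5.1}. Applying \eqref{eq5.3} to $f=gw$, we conclude that $\|b\|_1\to0$.

Set $h_k=-p_b/w$. It is real, and (F1) holds by \eqref{eq5.4}. The measure $\nu^{(k)}=\sigma-p_bm$ has a density in $\W$ with respect to $m$, and it lies between $\nu/2$ and $2\nu$ for large $k$. Its Fourier transform equals ${\bf 1}_{\{0\}}$ on $\Delta$. As $\Lambda^{(k)}=\Lambda$, this proves (F2). By \eqref{eq3.4}, the sum in (F3) is at most
$$
\sum_{\lambda\in\Lambda\setminus\{\tau\}}\Big(|\widehat{g\nu}(\lambda-\xi+\tau)|+|\widehat{\overline g\nu}(\lambda-\xi-\tau)|\Big)+C\|p_b\|_\W ,
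$$
and this tends to $0$ by \eqref{eq5.2}, \eqref{eq5.3} and \eqref{eq5.4}.

Thus $\A$ is flexible. Theorem \ref{th3.4}, applied to $(w_0m,\Lambda)$, gives a Rajchman measure with spectrum $\Lambda$ and with the same support as $m$. \eproof

\bigskip

\noindent{\bf Proof of Theorem \ref{th1.4}.} Both sequences are positive, with ratios eventually bounded away from $1$. So \eqref{eq5.2} holds when $\tau_k$ is the $k$-th term, and any measure with such a spectrum is singular by Lemma \ref{le2.2}(ii). For the existence statements, it remains to check that $\Delta$ is separated and that \eqref{eq5.1} holds.

\medskip
(i) Choose $q>2$ and $n_0$ such that $\lambda_{n+1}\ge q\lambda_n$ for $n\ge n_0$. Let $B_n=\{\lambda_n-\lambda_j:j<n\}$, so that $\Delta$ is the union of $\{0\}$ and the sets $\pm B_n$. For $n\ge n_0$,
$$
B_1\cup\cdots\cup B_n\subset(0,\lambda_n)\quad\text{and}\quad B_{n+1}\subset[(q-1)\lambda_n,\ \lambda_{n+1}).
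$$
The gaps between these successive blocks are at least $(q-2)\lambda_n$. Within each $B_n$, distinct points are no closer than distinct points of $\Lambda$. Hence $\Delta$ is separated.

Let $\tau_k=\lambda_k$ with $k>n_0$. An element of $\Delta\setminus(\tau_k-\Lambda)$ is not in $B_k$. So it is either at most $\lambda_{k-1}\le\tau_k/2$, or at least $(q-1)\tau_k$. This gives \eqref{eq5.1}.

\medskip
(ii) Let $\Lambda=\{\theta^n:n\ge0\}$. Suppose first that $\theta^a=\theta^b+1$ with $a>b\ge0$, and that $\Lambda$ is a bi-zero set of $\mu$. Then $\theta^n=\theta^{n+a}-\theta^{n+b}$ is a zero of $\widehat\mu$ for every $n\ge0$. So the constant function is orthogonal to $e_\Lambda$, and $\Lambda$ is not a spectrum.

Now suppose that there is no such relation. If $\Delta$ were not separated, there would be nonzero numbers
$$
z_l=\theta^{a_l}-\theta^{b_l}-\theta^{c_l}+\theta^{d_l}\to0
$$
with nonnegative integer exponents. Pass to a subsequence along which the difference of any two exponents is constant or tends to $\pm\infty$. Group together the terms whose exponents differ by constants. Each group has a sum of the form $c\,\theta^{n_l}$, where $c$ is independent of $l$ and $n_l\ge0$ is one of its exponents. As $z_l\ne0$, some group has $c\neq0$, and the highest such group dominates the others. Then $|z_l|\ge|c|/2$ for large $l$, a contradiction. Hence $\Delta$ is separated.

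Next we note that
$$
c_0=\inf_{i,j\ge1}|1-\theta^{-i}-\theta^{-j}|>0 .
$$
Indeed, a zero value with $j\ge i$ would give $\theta^j=\theta^{j-i}+1$, and every limit value as $\max\{i,j\}\to\infty$ is at least $1-1/\theta$.

Let $\tau_k=\theta^k$, and let $\gamma=\theta^a-\theta^b$ be an element of $\Delta$ outside $\tau_k-\Lambda$. Then $a\ne k$. If $a<k$ or $b\ge a$, then $\tau_k-\gamma\ge(1-1/\theta)\theta^k$. Otherwise $a>\max\{k,b\}$, and
$$
|\tau_k-\gamma|=\theta^a\,|1-\theta^{k-a}-\theta^{b-a}|\ge c_0\theta^k .
$$
So \eqref{eq5.1} holds, and Proposition \ref{pr5.1} completes the proof. \eproof

\bigskip

\section{\bf Remarks}

The gauge in Theorem \ref{th1.1} has to be unbounded. Suppose that the conclusion held with a constant $C$ in place of $\omega$. Then $C^{-1}m\le\mu\le Cm$ on all Borel sets, so the norms of $L^2(\mu)$ and $L^2(m)$ would be equivalent. A spectrum of $\mu$ would then give an exponential Riesz basis, and in particular a frame, for $L^2(m)$. There is no such frame for the middle-third Cantor measure \cite{PLT}, for surface measure on the sphere \cite{ILLW}, or for the measure $2x\,dx$ on $[0,1]$ \cite{Lai}. This leaves the following question.

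\medskip
{\it If $L^2(m)$ has an exponential Riesz basis and $m$ is singular and has no atoms, is there a spectral measure $\mu$ with $C^{-1}m\le\mu\le Cm$ for some $C$?}
\medskip

Theorem \ref{th1.1} applies to each of the measures $\mu_{\rho,N}$ of \cite{DHL}, and to self-similar measures with unequal weights. So there are spectral measures on the same sets, with the same local dimensions and the same multifractal level sets. The obstructions in \cite{DHL,DC,Lu} therefore depend on exact self-similarity. Our measures are not constructed to be self-similar, and we make no claim about the conjecture of {\L}aba and Wang \cite{LW}.

\medskip

Finally, the Fourier decay in Theorem \ref{th1.1}(iii) has no power rate. This is forced by our lacunary spectra, since decay of order $|\xi|^{-\g amma/2}$ requires $\sum_{\lambda\ne0}|\lambda|^{-\gamma}=\infty$ over the spectrum \cite{ILLW}. On the other hand, spectral Salem measures do exist on suitable Moran sets \cite{LSX}. We do not know the answer to the following.

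\medskip
{\it Does every compact Salem set of positive dimension carry a spectral Salem measure of the same dimension?}

\bigskip

\end{document}
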